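\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mquestion*}{Main Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Tbb}{\mathbb T}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Kbb}{\mathbb K}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stable clustering in Newtonian universes]{Nonlinear Jeans instability and stable clustering in expanding Newtonian universes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gravitational instability is expected to turn small perturbations of an expanding universe into bound objects which leave the Hubble flow for good. We study this on the periodic Einstein--de Sitter background, for the Euler--Poisson system with $\gamma>4/3$ and for the Vlasov--Poisson system, with no symmetry and no added source terms. We prove that every solution has an asymptotic binding energy, and that this energy is positive exactly when the comoving energy falls below a logarithmic threshold at some time. In that case stable clustering takes place: a fixed fraction of the mass lies in a ball of fixed physical radius at all late times, the density contrast grows at least like $t^2$, and the virial theorem holds asymptotically. For the gas, generic small perturbations have unbounded density contrast, also beyond shocks. For collisionless matter, stable clustering occurs for an open set of data which accumulates at every smooth, rapidly decreasing, isotropic homogeneous state. The proofs use a virial inequality on the torus, obtained from a maximum principle, and an ejection theorem for spherical collapse.
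\end{abstract}

\maketitle

\section{Introduction}

The accepted explanation of the \emph{clustering of matter} in the universe is gravitational instability \cite{Peebles}. Its linear theory goes back to Jeans \cite{Jeans} and, for an expanding Newtonian universe, to Bonnor \cite{Bonnor}. It predicts that the density contrast grows like $t^{2/3}$ while it is small. For the nonlinear stage, cosmologists use the hypothesis of \emph{stable clustering} \cite{DP,Peebles}. Overdense regions should collapse, virialize, and then keep their physical size, so that their density contrast grows like $t^2$. The lack of nonlinear theorems on the Jeans instability was pointed out by Rendall \cite{Rendall}. Liu \cite{Liu} proved nonlinear growth in the presence of pressure, for spherically symmetric perturbations of a background with inhomogeneous entropy, after adding a damping term and an entropy source to the equations. In this article we treat the unmodified equations, for all time.

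Let $a=t^{2/3}$ be the scale factor and $s=\log a\ge0$. We write the physical position as $X=ax$ with $x\in\Tbb^3=\Rbb^3/\Zbb^3$, and the physical density as $\rho/(6\pi t^2)$. The gravitational constant is $1$. The density contrast is $\delta=\rho-1$, and
\begin{equation}\label{e:poisson}
\Delta\phi=\rho-1,\qquad \int\rho\,dx=1,\qquad \int\phi\,dx=0 .
\end{equation}
For a polytropic \emph{gas} with velocity $u=dx/ds$, the Euler--Poisson system reads
\begin{gather}
\partial_s\rho+\dv(\rho u)=0,\qquad
\partial_s(\rho u)+\tfrac12\rho u+\dv(\rho u\otimes u)+\nabla(\kappa\rho^\gamma)=-\tfrac32\rho\nabla\phi,\label{e:EP}\\
\kappa=\kappa(s)=\kappa_0e^{-(3\gamma-4)s},\qquad\kappa_0>0.\label{e:kappa}
\end{gather}
For \emph{collisionless matter} with momentum $p=a^2\dot x$, the Vlasov--Poisson system reads
\begin{equation}\label{e:VP}
\partial_tf+a^{-2}p\cdot\nabla_xf-\tfrac23a^{-1}\nabla\phi\cdot\nabla_pf=0,\qquad\rho=\int f\,dp .
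\end{equation}
Here $u=\frac32a^{-1/2}p$, and the physical velocity is $\dot X=\dot ax+p/a$. Any other period reduces to the period $1$ by scaling.

\subsection{Reviews on the homogeneous models}
Two families of explicit solutions will be used.
\begin{enumerate}[leftmargin=*,label=(R\arabic*)]
\item \emph{Background solutions.} These are $(\rho,u)=(1,0)$ for \eqref{e:EP}, and $f=F(p)$ with $\int F=1$ for \eqref{e:VP}. The scale factor solves $\ddot a=-\mu/a^2$, $\mu=2/9$, with zero energy.
\item \emph{Recollapsing solutions (reference solutions).} Replacing $a$ by a solution $R$ of $\ddot R=-\mu/R^2$ with negative energy gives a homogeneous universe that collapses in finite time. A ball of it, placed in a cavity of the background as in \cite{ES}, is the usual model of a forming structure \cite{Peebles}. This model does not say what happens after the collapse.
\end{enumerate}

\subsection{Questions}
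\begin{mquestion*}\
\begin{enumerate}[leftmargin=*]
\item Can the Jeans instability saturate at a bounded density contrast?
\item Can arbitrarily small perturbations produce permanent bound structures?
\item How are such solutions recognized, and how fast does their density contrast grow?
\end{enumerate}
\end{mquestion*}

\subsection{Assumptions of the model}
By \eqref{e:poisson}, $\rho\nabla\phi=\dv\Theta$, where
\[
\Theta=\nabla\phi\otimes\nabla\phi-\tfrac12|\nabla\phi|^2\,\mathbb I+\phi\,\mathbb I .
\]
Both models lead to the moment equations
\begin{equation}\label{e:mom}
\partial_s\rho+\dv m=0,\qquad \partial_sm+\tfrac12m+\dv\bigl(S+\tfrac32\Theta\bigr)=0,\qquad S=\Kbb+P\,\mathbb I,
\end{equation}
with $\Kbb\ge m\otimes m/\rho$ and $P\geq0$. We define
\begin{gather*}
T=\frac12\int\tr\Kbb+\frac1{\gamma-1}\int P,\qquad W=-\frac34\int|\nabla\phi|^2,\qquad \E=T+W,\\
\D=\frac12\int\tr\Kbb+\frac{3\gamma-4}{\gamma-1}\int P .
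\end{gather*}
The Layzer--Irvine energy equation \cite{Layzer,Peebles}, with room for dissipation in shocks, is
\begin{equation}\label{e:LI}
\frac{d\E}{ds}\le-\D .
\end{equation}
In physical units, the peculiar energy of a cell is a constant multiple of $e^{-s}\E$. By a \emph{solution} we mean one of the following.

\begin{enumerate}[leftmargin=*,label=(A\arabic*)]
\item\label{A1} \emph{Dissipative solutions of the gas, $\gamma>4/3$.} The density $\rho\ge0$ is weakly continuous from $[0,\infty)$ to $L^\gamma$. The measures $\Kbb\ge m\otimes m/\rho$ and $P\ge\kappa\rho^\gamma$ are locally bounded in $s$. The relations \eqref{e:poisson}, \eqref{e:mom} and \eqref{e:LI} hold in distributions.

This class is modelled on \cite{BFH}. It contains all weak solutions of \eqref{e:EP} that satisfy the energy inequality. It also contains those of the non-isentropic gas with entropy bounded below. Global dissipative solutions exist for all smooth data with positive density (Appendix~\ref{s:exist}).

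\item\label{A2} \emph{Classical solutions of \eqref{e:VP}.} The data at $t=1$ belong to
\[
\mathcal X=\Bigl\{f\in C^1_c(\Tbb^3\times\Rbb^3):\ f\ge0,\ \iint f=1\Bigr\}.
\]
These solutions are global and unique \cite{RR}. Here $m=\int uf\,dp$, $\Kbb=\int u\otimes uf\,dp$, $P=0$, and \eqref{e:LI} is an equality. We put $\gamma=5/3$ and define $\kappa$ by \eqref{e:kappa} with $\kappa_0=\frac9{20}\bigl(\frac{4\pi}{3}\|f\|_\infty\bigr)^{-2/3}$.
\end{enumerate}
In both cases
\begin{equation}\label{e:T}
T\ge\frac{\kappa}{\gamma-1}\int\rho^\gamma,\qquad c\,T\le\D\le C\,T .
\end{equation}
In case \ref{A2} the first bound holds because, for given $\rho$ and $\|f\|_\infty$, the integral $\int|p|^2f\,dp$ is smallest when $f$ fills a ball. We always take the right-continuous representative of the nonincreasing function $\E$.

\subsection{Main theorems}
Let
\[
\ell(s)=\log\bigl(2+1/\kappa(s)\bigr),\qquad N(s,r)=\iint_{a|x-y|\le r}\rho(s,x)\rho(s,y)\,dx\,dy .
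\]
Thus $\ell$ grows like $\log t$, and $N\le1$ is the fraction of pairs at physical distance at most $r$. The volume average of the two-point correlation function is $3a^3N/(4\pi r^3)-1$. Stable clustering predicts that it is of order $a^3$ at fixed $r$, that is, that $N$ stays bounded below.

\begin{theorem}\label{t:1}
There is $C_*>0$, depending only on $\gamma$, with the following property. For every solution in \ref{A1} or \ref{A2}, the binding energy
\[
B=-\lim_{s\to\infty}e^{-s}\E(s)\in[0,\infty)
\]
exists, and the following statements hold.
\begin{enumerate}[leftmargin=*]
\item $B>0$ if and only if
\begin{equation}\label{e:crit}
\E(s)<-C_*\ell(s)\quad\text{for some }s\ge0 .
\end{equation}
\item If $B>0$, there are $c,C,r>0$ such that $N(s,r)\ge c$ for all large $s$. At each such time some ball of physical radius $r$ contains a fraction at least $c$ of the mass, and
\begin{equation}\label{e:rate}
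\|\delta\|_{L^q}\ge c\,t^{2-2/q}\quad(1<q\le\infty),\qquad \|\delta\|_{L^q}\le C\,t^{2-2/q}\quad(1<q\le\gamma).
\end{equation}
Moreover, the solution virializes:
\begin{equation}\label{e:virthm}
\lim_{s\to\infty}\ \int_s^{s+1}\!\!\int_{\Tbb^3}\tr S\ \Big/\int_s^{s+1}|W|=1 .
\end{equation}
\item If $B=0$, there is $C>0$ such that for all $s\geq0$ and $r>0$,
\[
\int_0^sT\le C(1+s),\qquad\int_s^{s+1}N(s',r)\,ds'\le Cr(1+s)e^{-s}.
\]
\end{enumerate}
\end{theorem}

We say that a solution \emph{clusters} if $B>0$. The next theorem shows that the instability does not saturate.

\begin{theorem}\label{t:2}
\begin{enumerate}[leftmargin=*]
\item If a solution in \ref{A1} or \ref{A2} has $\E<0$ at some time, then
\begin{equation}\label{e:unb}
\lim_{s\to\infty}\|\delta(s)\|_{L^q}=\infty\qquad\text{for all }q>6/5 .
\end{equation}
\item Let $\gamma>4/3$ and $\kappa_0>0$. For every smooth pair $(\delta_0,u_0)$ with $\int\delta_0=0$, outside a closed subspace of infinite codimension, there are $s_*,\epsilon_*>0$ such that the following holds for $0<|\epsilon|<\epsilon_*$. The classical solution of \eqref{e:EP} with data $(1+\epsilon\delta_0,\epsilon u_0)$ exists on $[0,s_*]$, and every dissipative solution that continues it satisfies \eqref{e:unb}.
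\end{enumerate}
\end{theorem}

The last theorem follows collisionless matter all the way from a small perturbation to a permanent bound structure.

\begin{theorem}\label{t:3}
Let $\mathcal C\subset\mathcal X$ be the set of data for \eqref{e:VP} whose solutions cluster.
\begin{enumerate}[leftmargin=*]
\item $\mathcal C$ is open in $\mathcal X$ for the norm $\|f\|_{L^\infty}+\|(1+|p|^2)f\|_{L^1}$.
\item Let $F(p)$ be any radial probability density in the Schwartz class, for example a Maxwellian. There are smooth $f_n\in\mathcal C$ such that, for all $k$ and $\alpha$,
\[
\bigl\|(1+|p|)^k\partial_{x,p}^\alpha(f_n-F)\bigr\|_{L^\infty}\to0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The logarithm in \eqref{e:crit} is optimal, because of filaments. If $\rho$ is independent of $x_3$, then $|W|\le C\log(2+\|\rho\|_{L^\gamma})$, so such solutions have $B=0$. Yet for small $\kappa_0$, a cylinder of gas at rest, with unit mass and radius $\kappa_0^{1/(2\gamma-2)}$, has $\E\le-c\,\ell(0)$. In contrast, a ball of gas at rest with radius $\kappa_0^{1/(3\gamma-3)}$ satisfies \eqref{e:crit}.
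\end{remark}

\begin{remark}
For the gas we do not decide whether the small perturbations of Theorem~\ref{t:2} have $B>0$. For collisionless matter we do not prove that clustering is generic. The ball in Theorem~\ref{t:1} may move, and we do not claim convergence to a steady state.
\end{remark}

\subsection{Overviews and outlines}
Put $V=\int\tr S+W$. Then $V=\E+\D$, and \eqref{e:LI} becomes
\begin{equation}\label{e:LI2}
\frac{d\E}{ds}\le\E-V .
\end{equation}
So a negative energy grows like $e^s$ if $V$ is not too negative on average. There are two difficulties.
\begin{enumerate}[leftmargin=*,label=(Q\arabic*)]
\item The torus has no dilation field, so the usual virial identity is not available.
\item Collapse alone does not give \eqref{e:crit}. The energy $\E$ stays bounded during a dust-like collapse, while the threshold diverges as the amplitude of the perturbation tends to zero.
\end{enumerate}

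In \S\ref{s:2} we deal with (Q1). At each time we cut the torus along the plane on which the averaged potential is largest. A maximum principle shows that the motion of the cut contributes with a favourable sign. Maximality also bounds the mass near the cut, so the attraction across it is at most logarithmic. This gives Theorem~\ref{t:1}.

In \S\ref{s:3} we deal with (Q2). We let a homogeneous ball collapse, and we show that its bounce ejects matter. If nothing escaped, the ball would re-expand in an approximate Hubble flow. Particles that arrive late would then gain energy and escape after all. The ejected matter loses its kinetic energy to the expansion, and by \eqref{e:LI} this drives $\E$ far below the threshold.

\subsection{Related works}
Global existence for \eqref{e:VP} is due to Rein and Rendall \cite{RR}. Rein \cite{Rein} proved that the homogeneous solutions are stable when the scale factor has positive energy, and noted that his proof does not cover the Einstein--de Sitter case. For fluids, stability is known with a cosmological constant \cite{BRR} and for an isothermal gas with $a=t^\alpha$, $\alpha>2/3$ \cite{FMOOW}. Bernhardt, Fajman and Wyatt \cite{BFW} proved stability of the Einstein--de Sitter universe for the Einstein--Euler system with $\gamma<4/3$, and conjectured instability for $\gamma>4/3$. Collapsing isolated stars with $\gamma<4/3$ were constructed in \cite{GHJ}. The closest instability result is \cite{Liu}. We know of no earlier proof of stable clustering for an open set of data in either model.

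Several ideas come from elsewhere. Our cut is the antipode of a Fr\'echet mean on the circle, and the fact that there is little mass near this antipode is known in statistics \cite{HH}. The ejection of late particles in a cold collapse was observed numerically, and explained, by Joyce, Marcos and Sylos Labini \cite{JMS}. Step 2 in \S\ref{s:eject} is a continuum version of the classical analysis of parabolic motions in the $N$-body problem. The velocity bound in Lemma~\ref{l:cheese} is Horst's argument \cite{Horst}.

\subsection{Notations}
On $\Tbb^3$, $|x-y|$ is the periodic distance. We write $\|\cdot\|_q$ for the $L^q$ norm and $x=(x',z)\in\Tbb^2\times\Tbb$. Dots are derivatives in physical time. The constants $c,C>0$ may change from line to line.

\section{Virial formulations and proofs of Theorems \ref{t:1} and \ref{t:2}}\label{s:2}

In \S\ref{s:en}--\S\ref{s:vir}, the constants $c,C$ depend only on $\gamma$.

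\subsection{Energy bounds}\label{s:en}
For $g\ge0$ and $k>0$, the inequalities of H\"older and Young give
\begin{equation}\label{e:interp}
\|g\|_{6/5}^2\le\Bigl(\int g\Bigr)^{\frac{5\gamma-6}{3\gamma-3}}\Bigl(\int g^\gamma\Bigr)^{\frac1{3\gamma-3}}
\le k\int g^\gamma+k^{-\frac1{3\gamma-4}}\Bigl(\int g\Bigr)^{\frac{5\gamma-6}{3\gamma-4}} .
\end{equation}
Since $|W|\le C\|\rho\|_{6/5}^2$, it follows from \eqref{e:T} that for a.e.\ $s$,
\begin{equation}\label{e:apriori}
|W|\le\tfrac12T+C\kappa^{-\frac1{3\gamma-4}},\qquad T\le2\E+C\kappa^{-\frac1{3\gamma-4}} .
\end{equation}
Now $\kappa^{-1/(3\gamma-4)}$ is a multiple of $e^s$. Hence, with $C'$ depending on the solution,
\begin{equation}\label{e:upper}
T+|W|\le C'e^s,\qquad\|\rho\|_q\le C'a^{3-3/q}\quad(1\le q\le\gamma).
\end{equation}
The second bound holds for every $s$, by weak continuity. The embedding $L^\gamma\subset H^{-1}$ is compact, so $W$ is continuous. Therefore
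\begin{equation}\label{e:WE}
W(s)\le\E(s)\qquad\text{for every }s .
\end{equation}

\subsection{The attraction across a plane}
Define the following periodic functions of $z\in\Rbb$:
\[
\sigma=\int_{\Tbb^2}\rho\,dx',\qquad\psi=\int_{\Tbb^2}\phi\,dx',\qquad
\Gamma=\frac12\int_{\Tbb^2}\bigl(|\nabla_{x'}\phi|^2-|\partial_z\phi|^2\bigr)dx' .
\]
Then $\partial_z^2\psi=\sigma-1$, $|\psi|\le1$, and $\int_{\Tbb^2}\Theta_{33}\,dx'=\psi-\Gamma$. A subscript $h$ denotes convolution in $z$ with $j_h(z)=e^{-|z|/h}/(2h)$.

\begin{lemma}\label{l:cut}
Let $\rho\in L^\gamma(\Tbb^3)$ be a probability density and $0<h\le1/4$. Let $z_0$ be a maximum point of $\psi_h$, and put $Z_i=\Tbb^2\times(z_0+(i-1)h,z_0+(i+2)h)$ for $i\in\Zbb$. Then
\begin{equation}\label{e:cut}
\int_{Z_i}\rho\le C(1+|i|)h,\qquad
\Gamma_h(z_0)\le C\log\frac1h+\frac Ch\sum_{i\in\Zbb}e^{-|i|}\|\rho\|_{L^{6/5}(Z_i)}^2 .
\end{equation}
\end{lemma}

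\begin{proof}
We may take $z_0=0$. For every $d>0$,
\[
\int_\Rbb(d-|z|)_+(\sigma_h-1)\,dz=\psi_h(d)+\psi_h(-d)-2\psi_h(0)\le0 .
\]
Using this with $4d$ in place of $d$ gives $\int_{-2d}^{2d}\sigma_h\le8d$. If $d\ge h$, at least half of the mass of $j_h$ lies in $[-d,d]$. Hence
\begin{equation}\label{e:maxfn}
\int_{-d}^d\sigma\le16d\qquad\text{for all }d\ge h .
\end{equation}
This proves the first bound.

Expand in Fourier series in $x'$, with $k\in2\pi\Zbb^2$. For $k\ne0$ put
\[
A_k^\pm(z)=\int_0^\infty e^{-|k|y}\rho_k(z\pm y)\,dy .
\]
Then $\phi_k=-(A_k^-+A_k^+)/(2|k|)$ and $\partial_z\phi_k=(A_k^--A_k^+)/2$. Thus $|k|^2|\phi_k|^2-|\partial_z\phi_k|^2=\operatorname{Re}(A_k^-\overline{A_k^+})$. The mode $k=0$ contributes $-\frac12|\partial_z\psi|^2\le0$ to $\Gamma$. Therefore, with $x,y\in\Tbb^2\times\Rbb$,
\begin{equation}\label{e:Gamma}
\Gamma(z)\le\frac12\iint_{x_3<z<y_3}|\mathcal K(y-x)|\,\rho(x)\rho(y)\,dx\,dy,\qquad
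\mathcal K(\xi)=\sum_{k\ne0}e^{-|k|\xi_3+ik\cdot\xi'} .
\end{equation}
Summing absolute values gives $|\mathcal K|\le C\xi_3^{-2}e^{-\xi_3}$. Also, $1+\mathcal K$ is the periodization in $\xi'$ of the Poisson kernel $\xi_3/(2\pi|\xi|^3)$. So $|\mathcal K|\le C|\xi|^{-2}$ for $\xi_3\le1/4$. The computation leading to \eqref{e:Gamma} is valid for smooth $\rho$. It extends to $\rho\in L^\gamma$, for a.e.\ $z$, because both sides are continuous from $L^\gamma$ to $L^1(dz)$.

Let $z\in[ih,(i+1)h]$. By \eqref{e:maxfn}, $\int_{z-d}^{z+d}\sigma\le C(1+|i|)d$ for $d\ge h$. So the pairs with $d\le y_3-x_3\le2d$ contribute at most $C(1+|i|)^2e^{-d}$ to \eqref{e:Gamma}. Summing over $d=h,2h,4h,\dots$ gives $C(1+|i|)^2\log(1/h)$.

The remaining pairs have $y_3-x_3<h$ and lie in $Z_i\times Z_i$. The set of $z$ that separate such a pair has length at most $|x-y|$. So the integral of their contribution over $z\in[ih,(i+1)h]$ is at most
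\[
C\iint_{Z_i\times Z_i}\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy\le C\|\rho\|^2_{L^{6/5}(Z_i)},
\]
by the Hardy--Littlewood--Sobolev inequality. Since $j_h\le Ce^{-|i|}/h$ on $[ih,(i+1)h]$, summation over $i$ completes the proof.
\end{proof}

\subsection{A virial inequality on the torus}\label{s:vir}

\begin{proposition}\label{p:vir}
Suppose that a solution has $\E(s_0)\le0$. Then for every nonnegative $\chi\in C_c^\infty((0,1))$,
\[
\int\chi(s-s_0)V(s)\,ds\ge-C\|\chi\|_{C^2}\,\ell(s_0).
\]
\end{proposition}

\begin{proof}
We have $V=V_1+V_2+V_3$ with $V_j=\int(S_{jj}+\frac32\Theta_{jj})$, so it is enough to treat $V_3$. We work on $[s_0,s_0+1]$, where $\kappa$ is comparable to $\bar\kappa=\kappa(s_0)$.

\emph{Step 1: the equation for $\psi_h$.} Let $\bar S\ge0$ be the marginal of $S_{33}$ in $z$, and let $\mathcal L=\partial_s^2+\frac12\partial_s$. By \eqref{e:mom}, $\mathcal L\sigma=\partial_z^2(\bar S+\frac32\psi-\frac32\Gamma)$. We integrate twice in $z$, use that $\psi$ has mean zero, and convolve with $j_h$. This gives
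\begin{equation}\label{e:psi}
\mathcal L\psi_h=G,\qquad G(s,z):=\bar S_h+\tfrac32\psi_h-\tfrac32\Gamma_h-V_3(s).
\end{equation}
For fixed $h$, the function $G$ is bounded, and it is Lipschitz in $z$ uniformly in $s$.

\emph{Step 2: the source at a maximum point.} We choose $h$ so that, for a.e.\ $s$ and every maximum point $z_0$ of $\psi_h(s,\cdot)$,
\begin{equation}\label{e:G}
G(s,z_0)\ge-V_3(s)-C\ell(s_0).
\end{equation}
In case \ref{A1}, apply \eqref{e:interp} on each $Z_i$ with $k=c\bar\kappa$, where $c$ is small. We have $S_{33}\ge\kappa\rho^\gamma$ and $h^{-1}\sum_ie^{-|i|}\mathbf 1_{Z_i}\le Cj_h(z-z_0)$. So \eqref{e:cut} yields
\[
\tfrac32\Gamma_h(z_0)\le\bar S_h(z_0)+C\log(1/h)+C\bigl(h^{2\gamma-2}/\bar\kappa\bigr)^{\frac1{3\gamma-4}} .
\]
We take $h=\min\{1/4,\bar\kappa^{1/(2\gamma-2)}\}$.

In case \ref{A2}, \eqref{e:T}, \eqref{e:apriori} and $\E\le0$ give $\int\rho^{5/3}\le C\bar\kappa^{-2}$. Then \eqref{e:cut} and the first inequality in \eqref{e:interp} yield
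\[
\Gamma_h(z_0)\le C\log(1/h)+Ch^{1/6}/\bar\kappa .
\]
We take $h=\min\{1/4,\bar\kappa^6\}$. In both cases \eqref{e:G} follows.

\emph{Step 3: the maximum principle.} Let $I(s)=\max_z\psi_h(s,z)$, so that $|I|\le1$. By \eqref{e:psi}, the functions $\psi_h(\cdot,z)$ are uniformly bounded in $W^{2,\infty}$. Hence $I$ is semiconvex. It has a second order Taylor expansion at a.e.\ $s$, and its distributional second derivative is at least the pointwise one.

Almost every $s$ is a Lebesgue point of $G(\cdot,z)$ for all rational $z$, and hence for all $z$. At such an $s$, every $\psi_h(\cdot,z)$ is twice differentiable and \eqref{e:psi} holds pointwise. If $z_0$ maximizes $\psi_h(s,\cdot)$, then $I-\psi_h(\cdot,z_0)$ has a minimum at $s$. Thus $\mathcal LI(s)\ge G(s,z_0)$ for a.e.\ $s$. By \eqref{e:G},
\[
\mathcal LI\ge-V_3-C\ell(s_0)
\]
in distributions. We test this with $\chi(s-s_0)$ and use $|I|\le1$.
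\end{proof}

\subsection{Proof of Theorem \ref{t:1}}
\emph{The limit, and statement (1).} If $\E>0$ at all times, then $B=0$ and \eqref{e:crit} fails. Otherwise, let $\chi\ge0$ be smooth with unit integral and support in $(0,d)$, $d\le1$. Put $\E_\chi(s)=\int\chi(s')\E(s+s')\,ds'$. By monotonicity,
\begin{equation}\label{e:sand}
\E(s+d)\le\E_\chi(s)\le\E(s).
\end{equation}
If $\E(s_1)\le0$, then \eqref{e:LI2} and Proposition~\ref{p:vir} give $\E_\chi'\le\E_\chi+C_\chi\ell$ on $[s_1,\infty)$. Since $\ell(s)\le\ell(s_1)+(3\gamma-4)(s-s_1)$, integration yields
\begin{equation}\label{e:almost}
e^{-s_2}\E_\chi(s_2)\le e^{-s_1}\bigl(\E_\chi(s_1)+C_\chi\ell(s_1)\bigr)\qquad(s_2\ge s_1).
\end{equation}
By \eqref{e:upper} and \eqref{e:almost}, $e^{-s}\E_\chi$ has a finite limit. So \eqref{e:sand} gives $e^d\limsup e^{-s}\E\le\liminf e^{-s}\E$. Letting $d\to0$ shows that $B$ exists. It is nonnegative because $\E\le\E(0)$.

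Now fix one $\chi$, and let $C_*$ be the constant $C_\chi$ in \eqref{e:almost}. If \eqref{e:crit} holds at $s_1$, then the right side of \eqref{e:almost} is negative, and so $B>0$. The converse holds because $\ell(s)=O(s)$.

\emph{Statement (2).} The Green function of $-\Delta$ on $\Tbb^3$ is $1/(4\pi|x|)+O(1)$, so
\begin{equation}\label{e:green}
|W|=\frac3{16\pi}\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy+O(1).
\end{equation}
By \eqref{e:WE}, for all large $s$,
\[
\iint\frac{\rho(x)\rho(y)}{a|x-y|}\,dx\,dy\ge B .
\]
The pairs with $a|x-y|>r$ contribute at most $1/r$. By Young's convolution inequality and \eqref{e:upper}, the pairs with $a|x-y|<r_1$ contribute at most
\[
Ca^{-1}\|\rho\|_{4/3}^2(r_1/a)^{1/2}\le Cr_1^{1/2}.
\]
Fix $r$ large and $r_1$ small. The other pairs then contribute at least $B/2$, so $N(s,r)\ge Br_1/2$. Since $\rho$ has unit mass, some ball of comoving radius $r/a$ has mass at least $Br_1/2$. H\"older's inequality on this ball gives the lower bound in \eqref{e:rate}, and \eqref{e:upper} gives the upper bound.

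For nonnegative $\chi\in C_c^\infty((0,1))$ and large $s$, Proposition~\ref{p:vir} and \eqref{e:LI2} give
\[
-C_\chi e^{-s}\ell(s)\le e^{-s}\!\int\chi(s')V(s+s')\,ds'\le e^{-s}\!\int(\chi+\chi')(s')\,\E(s+s')\,ds' .
\]
The right side tends to $-B\int(\chi e^{s'})'\,ds'=0$. Since $|V|\le Ce^s$, we may let $\chi\to\mathbf 1_{(0,1)}$ in $L^1$. Hence $e^{-s}\int_s^{s+1}V\to0$. This proves \eqref{e:virthm}, because $|W|\ge Be^s/2$.

\emph{Statement (3).} By (1), $\E(s)\ge-C(1+s)$. So \eqref{e:LI} and \eqref{e:T} give $\int_0^sT\le C(1+s)$. Hence $\int_s^{s+1}|W|=\int_s^{s+1}(T-\E)\le C(1+s)$. Finally, $N\le Cre^{-s}(1+|W|)$ by \eqref{e:green}. \qed

\subsection{Proof of Theorem \ref{t:2}}
(1) We may assume $6/5<q<3/2$. Suppose that $\|\rho(s_n)\|_q\le C$ with $s_n\to\infty$. Along a subsequence, $\rho(s_n)\rightharpoonup\rho_*$ in $L^q$ and $\nabla\phi(s_n)\to\nabla\phi_*$ in $L^2$. Let $W_*$ be the potential energy of $\rho_*$. By \eqref{e:WE},
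\[
W_*\le\E_\infty:=\lim_{s\to\infty}\E(s)<0 .
\]
In particular $\E_\infty$ is finite, and $\int_0^\infty T<\infty$.

Consider the translates by $s_n$ on $(0,1)\times\Tbb^3$. Their fields $m$ and $S$ tend to zero, so their densities tend to $\rho_*$ in distributions. Also $\int_0^1W(s_n+s)\,ds\to\E_\infty\ge W_*$. Thus $\nabla\phi(s_n+\cdot)$ converges weakly in $L^2$ to $\nabla\phi_*$, and the limit of the norms is at most the norm of the limit. So the convergence is strong, and \eqref{e:mom} gives $\dv\Theta[\phi_*]=0$.

We have $\nabla\phi_*\in W^{1,q}$ and $3q/(3-q)>2$. By the Calder\'on--Zygmund differentiability theorem \cite[\S6.1]{EG}, at a.e.\ $x_0$,
\[
\nabla\phi_*(x_0+ry)=b+rAy+o(r)\quad\text{in }L^2(|y|<1),
\]
where $b=\nabla\phi_*(x_0)$ and $A=\nabla^2\phi_*(x_0)$. So the first order part of $\Theta[\phi_*]$, namely
\[
b\otimes Ay+Ay\otimes b+(b\cdot y-b\cdot Ay)\mathbb I,
\]
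is divergence free in $y$. This says that $(1+\tr A)b=0$. Hence $\rho_*\nabla\phi_*=0$ a.e. On $\{\rho_*>0\}$ we get $\nabla\phi_*=0$, so $\nabla^2\phi_*=0$ and $\rho_*=1$ a.e.\ on that set. As $\rho_*$ has mean one, $\rho_*\equiv1$. This contradicts $W_*<0$.

(2) By Jensen's inequality, $\D\ge(3\gamma-4)\kappa/(\gamma-1)$. So $\tilde\E=\E-\kappa/(\gamma-1)$ is nonincreasing, and it has the same limit as $\E$. By (1), it is enough to show that $\tilde\E(s_*)<0$.

Let $(\delta,u)$ solve the linearized system with data $(\delta_0,u_0)$. Its energy
\[
Q=\tfrac12\|u\|_2^2+\tfrac12\gamma\kappa\|\delta\|_2^2-\tfrac34\|\nabla\phi\|_2^2
\]
is a sum of nonincreasing contributions $Q_k$ of the Fourier modes. For $k\ne0$,
\[
\delta_k''+\tfrac12\delta_k'=\bigl(\tfrac32-\gamma\kappa|k|^2\bigr)\delta_k .
\]
The coefficient $\kappa$ is integrable, and the limiting exponents are $1$ and $-3/2$. By Levinson's theorem, $c_k=\lim e^{-s}\delta_k=\lim e^{-s}\delta_k'$ exists and is a nonzero linear functional of $(\delta_k(0),\delta_k'(0))$. The transverse part of $u_k$ decays, so $e^{-2s}Q_k\to-|c_k|^2/(4|k|^2)$. The exceptional subspace is the one on which all $c_k$ vanish. Outside it, $Q(s_*)<0$ for some $s_*$.

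By the local theory of symmetric hyperbolic systems, the classical solution exists on $[0,s_*]$ for small $\epsilon$, and it equals $(1+\epsilon\delta,\epsilon u)+O(\epsilon^2)$ uniformly there. Hence $\tilde\E(s_*)=\epsilon^2Q(s_*)+O(\epsilon^3)<0$. \qed

\section{Reference solutions-based constructions and proof of Theorem \ref{t:3}}\label{s:3}

\subsection{The data and the reference solution}
Fix a radial probability density $F_0\in C_c^\infty$, supported in $|p|\le p_0$. Fix a second one, $H$, supported in $|p|\le1$ and positive on $|p|\le1/2$. Put $r_0=1/4$ and $M_0=\mu r_0^3$.

The construction has three parameters: a large integer $n$, then a small $\eta>0$, and then a small $\lambda>0$. Let
\[
F(p)=(1-\eta)F_0(p)+\eta n^{-3}H(p/n),\qquad t_1=216n^6 .
\]
Let $0\le\zeta\le1$ be smooth and radial, with $\zeta=1$ for $|x|\le r_0$ and $\zeta=0$ for $|x|\ge r_0+1/n$. We consider the solution of \eqref{e:VP} with
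\begin{equation}\label{e:data}
f(t_1,x,p)=F\bigl(p+\lambda\zeta(x)x\bigr),\qquad x\in[-\tfrac12,\tfrac12]^3 .
\end{equation}
We label a particle by the values of $x$ and $q=p+\lambda\zeta x$ at time $t_1$. The physical mass is distributed over the labels as $(6\pi)^{-1}F(q)\,dx\,dq$. In particular, a cell has mass less than $1$.

As long as $f-F$ is supported in $|x|\le1/3$, it is spherically symmetric (Appendix~\ref{s:cauchy}). We may then extend $f$ by $F$ from the cell to all of $\Rbb^3$. By Newton's theorem, the physical position of a particle solves
\[
\ddot X=-\Omega(t,|X|)X,\qquad\Omega(t,r)=M(t,r)/r^3,
\]
where $M(t,r)$ is the physical mass within radius $r$.

The reference solution is given by
\[
\ddot R=-\mu/R^2,\qquad R(t_1)=a(t_1),\qquad\dot R(t_1)=\dot a(t_1)-\lambda/a(t_1).
\]
It satisfies $R\le a$. Its energy is $\frac12\dot R^2-\mu/R=-\epsilon<0$, where $\epsilon\to0$ as $\lambda\to0$. It collapses at a time $t_c\sim2\pi\mu(2\epsilon)^{-3/2}$. Put
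\[
\theta(t)=\int_{t_1}^tR^{-2}=\frac{\dot R(t_1)-\dot R(t)}\mu,\qquad\theta_a(t)=\int_{t_1}^ta^{-2}\le\frac1{2n^2}.
\]
The orbits of the reference solution are $R(x+\theta q)$, and those of the background are $a(x+\theta_aq)$. With $\tau=t-t_c$, we have as $\lambda\to0$
\begin{equation}\label{e:Rlim}
R\to|\tau|^{2/3},\qquad\theta\to\frac1{2n^2}+3|\tau|^{-1/3}\qquad\text{in }C^1_{\rm loc}(\tau<0).
\end{equation}
Define $t_2<t_3<t_c$ by $\theta(t_2)=n^{-2}$ and $\theta(t_3)=r_0/(10p_0)$. Then $t_c-t_2\to216n^6$ as $\lambda\to0$. Finally, put
\[
y_-=\begin{cases}r_0-n\theta,&t_1\le t\le t_2,\\ r_0-1/n-p_0(\theta-n^{-2}),&t_2\le t\le t_3,\end{cases}\qquad y_+=r_0+1/n+n\theta_a .
\]

\subsection{Comparison with the homogeneous models}

\begin{lemma}\label{l:comp}
Let $t<t_c$, and let $\omega\le\mu/R^3$ be bounded and measurable on $[t_1,t]$. Let $Y$ solve $\ddot Y=-\omega Y$ with the initial data of the particle $(x,q)$, where $|x|\ge3\theta(t)|q|$. Then $|Y|\ge R|x+\theta q|$ at time $t$. If also $\omega\ge\mu/a^3$, then $|Y|\le a|x+\theta_aq|$.
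\end{lemma}

\begin{proof}
Let $\ddot b=-\omega b$, with $b=a$ and $\dot b=\dot a-\lambda\zeta(x)/a$ at $t_1$. The Wronskian $R\dot b-\dot Rb$ starts nonnegative and does not decrease while $b>0$. So $b/R$ is nondecreasing. We have $Y=b(x+\vartheta q)$ with $\vartheta=\int_{t_1}^tb^{-2}$. With $\alpha=b(t)/R(t)\ge1$,
\[
0\le\theta-\vartheta\le(1-\alpha^{-2})\theta\le2(\alpha-1)\theta,\qquad|x+\vartheta q|\ge2\theta|q| .
\]
Hence $|x+\theta q|\le\alpha|x+\vartheta q|$, which is the first claim.

If $\omega\ge\mu/a^3$, then $b/a$ is nonincreasing. With $\beta=b(t)/a(t)\le1$ we get $0\le\vartheta-\theta_a\le(1-\beta^2)\vartheta\le2(1-\beta)\theta$. Hence $|x+\theta_aq|\ge\beta|x+\vartheta q|$.
\end{proof}

\begin{lemma}\label{l:cheese}
The following statements hold for $n$ large and $\eta,\lambda$ small.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item On $[t_1,t_2]$ we have $\mu/a^3\le\Omega\le\mu/R^3$. Moreover, $\Omega=\mu/R^3$ for $r\le Ry_-$, while $\Omega=\mu/a^3$ and $f=F$ for $r\ge ay_+$.
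\item There are $c,C>0$, depending only on $F_0$ and $H$, such that on $[t_2,t_4]$, where $t_4=t_c+c/\epsilon$, the function $f-F$ is supported in $|x|\le1/3$. On this interval the physical speeds and the physical density in $|x|<1/2$ are at most $C$.
\item On $[t_2,t_3]$ we have $r|\Omega-\mu/R^3|\le C_n\eta^{1/3}$ for $r\le Ry_-$, with $C_n$ independent of $\eta$ and $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The statement holds at $t_1$ and is closed in time. Suppose that it holds up to some time before $t_2$. The solution stays spherically symmetric a little longer. Define $\hat\Omega=\mu/R^3$ for $r\le Ry_-$ and $\hat\Omega=\mu/a^3$ for $r\ge ay_+$. In between, let $\hat\Omega$ be the point of $[\mu/a^3,\mu/R^3]$ nearest to $\Omega$. Put $Z(t)=\sup_rr|\Omega-\hat\Omega|$.

For a particle $X$, let $Y$ solve $\ddot Y=-\hat\Omega(t,|X(t)|)Y$ with the same data. Then
\[
|X-Y|\le d(t):=C\int_{t_1}^tZ ,
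\]
and we may assume that $d$ is small. For $|q|\le n$, the quantities $y_--|x+\theta q|$ and $|x+\theta_aq|-y_+$ are nonincreasing in time. A continuity argument therefore gives:
\begin{itemize}
\item[(a)] if $|x+\theta q|<y_--Cd$ at time $t$, then $|X|<Ry_-$ and $Y=R(x+\theta q)$ on $[t_1,t]$;
\item[(b)] if $|x+\theta_aq|>y_++Cd$ at time $t$, then $|X|>ay_+$ and $Y=a(x+\theta_aq)$ on $[t_1,t]$.
\end{itemize}
The particles with $|x|<3\theta|q|$ have $|x+\theta q|\le2r_0/5$, so they fall under (a). Lemma~\ref{l:comp} applies to all others.

The labels with $R|x+\theta q|\le r$ have mass $\mu r^3/R^3$, and those with $a|x+\theta_aq|\le r$ have mass $\mu r^3/a^3$. Consequently
\begin{align}
M&\le\mu(r+d)^3/R^3\quad(r\ge0),&M&\ge\mu(r-Cd)_+^3/R^3\quad(r\le Ry_-),\label{e:Min}\\
M&\ge\mu(r-d)_+^3/a^3\quad(r\ge Ry_-),&M&\le\mu(r+Cd)^3/a^3\quad(r\ge ay_+).\notag
\end{align}
These bounds give $r|\Omega-\hat\Omega|\le Cd$ for $r\ge d$. For $r\le d$ the same holds because the density is bounded. So $Z\le C\int Z$, and $Z=0$. Then $X=Y$, and the particles in $|X|>ay_+$ are exactly those in (b). Hence $f=F$ there.

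(ii) On $[t_1,t_2]$, inside $|x|<1/2$, we have $|\ddot X|\le\min\{\mu r/R^3,r^{-2}\}\le R^{-2}$. Since $\theta(t_2)=n^{-2}$, all speeds in this ball are at most $1$ at time $t_2$. As long as $f-F$ is supported in $|x|\le1/3$, particles that enter the ball later also do so with speed at most $1$.

Let $v\ge1$ be the larger of $1$ and the maximal speed in the ball on $[t_2,t]$. The physical density is at most $Cv^3$, so
\[
|\ddot X|\le\min\{Cv^3r,r^{-2}\}\le g(r):=\min\{Cv^2,r^{-2}\}.
\]
Thus $|\ddot X_i|\le g(|X_i|)$ for each coordinate. On an interval where $X_i$ is monotone, $\dot X_i^2$ changes by at most $4\int_0^\infty g\le Cv$. Hence $v^2\le C(1+v)$, and $v\le C$.

The physical radius of the support of $f-F$ therefore grows at a bounded rate. It is at most $0.3\,a(t_2)$ at time $t_2$, and $a(t_2)$ is comparable to $1/\epsilon$. This proves (ii).

(iii) Keep $\hat\Omega=\Omega$ for $t\le t_2$. For $t>t_2$, put $\hat\Omega=\mu/R^3$ if $r\le Ry_-$, and $\hat\Omega=\min\{\Omega,\mu/R^3\}$ otherwise. Define $Z$ and $Y$ as before, with $d=C_n\int_{t_2}^tZ$. The constants are independent of $\lambda$, because $t_3-t_2$, $R^{\pm1}$ and $\Omega$ are uniformly bounded on $[t_2,t_3]$.

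While $d$ is small, (a) and the first half of Lemma~\ref{l:comp} apply as before to the particles with $|q|\le p_0$. The component $\eta n^{-3}H(q/n)$ has mass at most $\eta$ in $|x|\le1/3$. So \eqref{e:Min} holds for $r\le a/3$, up to an additive error $\eta$. For $r\ge a/3$ we have $\hat\Omega=\Omega$. We use these facts for $r\ge d+\eta^{1/3}$, and the density bound for smaller $r$. This gives $Z\le C_n(d+\eta^{1/3})$. By Gronwall's inequality $Z\le C_n\eta^{1/3}$, which also keeps $d$ small.
\end{proof}

We now fix the parameters. By (i), (iii) and Gronwall's inequality, we can choose $\eta=\eta_n\le e^{-n}$ so that the following holds for all small $\lambda$ and all $q\in\Rbb^3$.
\begin{itemize}
\item[$(\ast)$] If $t\le t_3$ and $|x+\theta q|\le y_--1/n$ on $[t_1,t]$, then at time $t$ the particle $(x,q)$ is within $1/n$ of $R(x+\theta q)$, in position and in velocity.
\end{itemize}
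Then we choose $\lambda=\lambda_n$ so small that three conditions hold. First, $\epsilon\le\eta^8$. Second, the errors in \eqref{e:Rlim} are at most $1/n$ on $[-n,-1/n]$. Third, the solution extends backwards to $t=1$, where it is supported in $|p|\le n+1$ and is within $e^{-n}$ of $F$ in $C^n$. This last condition can be met by Appendix~\ref{s:cauchy}.

Let $f_n\in\mathcal X$ be the value of this solution at $t=1$. Then $f_n\to F_0$ in all the norms of Theorem~\ref{t:3}(2).

\subsection{The limit system near the collapse time}
We use the time $\tau=t-t_c$. The regions $t_2\le t\le t_4$, $|X|\le a/3$ exhaust $\Rbb\times\Rbb^3$ as $n\to\infty$. On them the density and the current are uniformly bounded, so the radial fields $\Omega X$ are uniformly bounded and uniformly Lipschitz in $(\tau,X)$. Along a subsequence they converge locally uniformly to a bounded Lipschitz field $M(\tau,|X|)X/|X|^3$.

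Let $|x|<r_0$ and $q\in\Rbb^3$. By $(\ast)$ and \eqref{e:Rlim}, the orbits with label $(x,q)$ converge in $C^1_{\rm loc}(\Rbb)$ to an orbit $X(\tau;x,q)$ of the limit field. Moreover, there is a constant $\tau_0>0$ such that
\begin{equation}\label{e:past}
X(\tau;x,q)=|\tau|^{2/3}x+3|\tau|^{1/3}q\quad\text{if }\tau\le-\tau_0\text{ and }|x|+3(|q|+p_0)|\tau|^{-1/3}<r_0 .
\end{equation}
In particular, $X$ and $\dot X$ are continuous in the label.

The labels with $r_0\le|x|\le r_0+2/n$ have mass $O(1/n)$. Those with larger $|x|$ are at distance at least $r_0a(t_2)$ at time $t_2$, so by Lemma~\ref{l:cheese}(ii) they miss any bounded set of $(\tau,X)$ when $n$ is large. Therefore
\[
M(\tau,r)=\m\{|X(\tau)|\le r\},\qquad d\m=(6\pi)^{-1}F_0(q)\mathbf 1_{|x|<r_0}\,dx\,dq .
\]
The total mass is $M_0$. Also $M\le Cr^3$, and $|\dot X|\le C$ for $\m$-a.e.\ label. The labels with $|q|>p_0$ are test particles in the limit. The potential is
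\[
\Phi(\tau,r)=-\int\frac{d\m}{\max\{r,|X|\}},\qquad\partial_r\Phi=\frac M{r^2},\qquad\partial_\tau\Phi=\int_{|X|>r}\frac{X\cdot\dot X}{|X|^3}\,d\m .
\]
The total energy is conserved. Letting $\tau\to-\infty$ and using \eqref{e:past} with dominated convergence, we find that it vanishes:
\begin{equation}\label{e:zero}
\int\Bigl(\frac12|\dot X|^2-\frac{M(\tau,|X|)}{|X|}\Bigr)d\m=0 .
\end{equation}

We shall use the following observation. Consider any radial field with $0\le M\le\bar M$, and put $e_{\bar M}=\frac12|\dot X|^2-\bar M/|X|$. Along an orbit,
\begin{equation}\label{e:escape}
\dot e_{\bar M}=(\bar M-M)\frac{X\cdot\dot X}{|X|^3},\qquad\frac{d}{d\tau}(X\cdot\dot X)\ge2e_{\bar M}.
\end{equation}
So if $X\cdot\dot X\ge0$ and $e_{\bar M}>0$ at one time, then afterwards $e_{\bar M}$ does not decrease and $|X|$ grows at least linearly. We call a particle \emph{free} if $X\cdot\dot X>0$ and $e_1>0$. Every particle of the limit system with $X\cdot\dot X\ge0$ and $e_{M_0}>0$ eventually becomes free.

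\subsection{The ejection of matter}\label{s:eject}

\begin{proposition}\label{p:eject}
In the limit system, some particle with $|x|<r_0$ and $q\in\Rbb^3$ becomes free.
\end{proposition}

\begin{proof}
Suppose that none does.

\emph{Step 1: confinement.} We claim that $e_{M_0}\le0$ on every orbit with $x\times q\ne0$. Such orbits avoid the origin. If $e_{M_0}>0$ and $X\cdot\dot X\ge0$, the particle becomes free. If $e_{M_0}>0$ and $X\cdot\dot X<0$, we use \eqref{e:escape} backwards in time. Then $|\dot X|$ stays bounded below as $\tau\to-\infty$, contrary to \eqref{e:past}. This proves the claim. Hence, for $\m$-a.e.\ label,
\begin{equation}\label{e:conf}
|\dot X|^2\le\frac{2M_0}{|X|},\qquad|X(\tau)|^{3/2}\le|X(0)|^{3/2}+r_0^{3/2}|\tau| .
\end{equation}

\emph{Step 2: the cloud re-expands in a Hubble flow.} For $\tau>0$ put $Y=\tau^{-2/3}X$, and let primes denote derivatives in $\varsigma=\log\tau$. Then
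\[
Y''+\tfrac13Y'=\tfrac29Y-MY/|Y|^3 ,
\]
and therefore
\[
(|Y|^2)''+(|Y|^2)'=|Y'|^2+2\tau^{2/3}\Bigl(\frac12|\dot X|^2-\frac M{|X|}\Bigr).
\]
By \eqref{e:conf}, $\m\{|Y|>1\}\to0$ as $\tau\to\infty$. On this set, $Y'+\frac23Y$ and the last term above are bounded.

Let $w$ be smooth, equal to $|Y|^2$ for $|Y|\le1$, and constant for $|Y|\ge2$. By \eqref{e:zero}, the bounded function $j(\varsigma)=\int w(Y)\,d\m$ satisfies
\[
j''+j'=K+o(1),\qquad K(\varsigma):=\int_{|Y|\le1}|Y'|^2\,d\m .
\]
Testing with a cutoff on the scale $L$ gives $\int_L^{2L}K=o(L)$. Hence there are $\varsigma_k\to\infty$ such that
\begin{equation}\label{e:hubble}
\int_{\varsigma_k-k}^{\varsigma_k+k}K\,d\varsigma\to0 .
\end{equation}

\emph{Step 3: the rescaled fields.} Put $L_k=e^{\varsigma_k}$ and $X^k(\tau)=L_k^{-2/3}X(L_k\tau)$. This scaling preserves the equations, the masses, and the property of being free. Let $M_k$ and $\Phi_k$ be the rescaled mass function and potential. We record three facts.

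First, by \eqref{e:past} and \eqref{e:conf},
\begin{equation}\label{e:F1}
M_k\to M_\infty:=\mu\min\{r^3/\tau^2,\,r_0^3\}\quad\text{locally uniformly on }\{\tau<0\}\cup\{r>r_0|\tau|^{2/3}\}.
\end{equation}

Second, fix $\tau_1>1$ and $r_1>0$. In the formula for $\partial_\tau\Phi$, write $\dot X=2X/(3\tau)+\tau^{-1/3}Y'$. By \eqref{e:hubble} and the bounds on $\{|Y|>1\}$,
\begin{equation}\label{e:F2}
\int_1^{\tau_1}\sup_{r\ge r_1}\Bigl|\partial_\tau\Phi_k(\tau,r)-\frac2{3\tau}\int_{|X^k|>r}\frac{d\m}{|X^k|}\Bigr|\,d\tau\to0 .
\end{equation}

Third, \eqref{e:zero} gives $M(\tau,r)^2/r\le\int|\dot X|^2d\m\le C\tau^{-2/3}(1+K)$. So there is an absolute constant $y_1\in(0,1/2)$ such that
\begin{equation}\label{e:F3}
M_k(\tau,y_1\tau^{2/3})\le M_0/2
\end{equation}
for all $\tau\in[1,\tau_1]$ outside a set whose measure tends to zero.

\emph{Step 4: a late particle.} Let $\beta>0$ be small. We claim that the field of $M_\infty$ has an orbit $\Xi$ with the following properties. It equals $|\tau|^{2/3}x+3|\tau|^{1/3}q$ for very negative $\tau$, with $|x|<r_0$. Its radius $r$ and its angular momentum $J=x\times q$ satisfy
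\[
r(0)=1,\qquad\dot r(0)<0,\qquad|e_{M_0}(0)|\le\beta,\qquad0<|J|\le\beta .
\]

To see this, take a unit vector $\nu$, a small $d>0$, and $x=(r_0-d)\nu$, $q=d\nu/3$. This orbit leaves the ball $r<r_0|\tau|^{2/3}$ at $\tau=-1$, with $\dot r=-(2r_0-d)/3$. Its Kepler energy $e_{M_0}$ is negative and of size $O(d)$. Hence $|(r^{3/2})\dot{}\,|<r_0^{3/2}$ afterwards. So the orbit stays outside the ball and keeps falling, and $0<r(0)<r_0$. Now perturb $q$ very slightly to make $J\ne0$. Then replace $\Xi$ by $L^{-2/3}\Xi(L\tau)$ with $L=r(0)^{3/2}$. This preserves $M_\infty$, multiplies $q$ by $L^{-1/3}$, and multiplies $e_{M_0}$ by $r(0)$. The claim follows. For small $\beta$, the orbit $\Xi$ stays in $1/2<r\le1$ for $0\le\tau\le1$.

Consider the particle with label $(x,L_k^{1/3}q)$. By \eqref{e:past}, its rescaled orbit coincides with $\Xi$ at a fixed very negative time. By \eqref{e:F1}, it converges to $\Xi$ in $C^1$ up to $\tau=1$. From now on $X$ denotes this rescaled orbit, and $r=|X|$. Its energy $E=\frac12|\dot X|^2+\Phi_k(\tau,r)$ satisfies $\dot E=\partial_\tau\Phi_k$. For large $k$,
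\[
\tfrac12<r<1,\qquad\dot r\le-\sqrt{M_0},\qquad|E|\le2\beta,\qquad|e_{M_0}|\le2\beta\qquad\text{at }\tau=1 .
\]

\emph{Step 5: the late particle escapes.} We first show that on any fixed interval $[1,\tau_1]$ it stays away from the origin, uniformly for large $k$. The inequality $|J|^2/(2r^2)-M_0/r\le E$ gives $1/r\le C_J(1+E_+)$. As long as $r\ge r_1$, \eqref{e:F2} shows that $\dot E\le M_0/r$, up to an error with integral $o(1)$. By Gronwall's inequality, $E$ and $1/r$ are bounded in terms of $J$ and $\tau_1$ only. Choosing $r_1$ small closes the argument. So \eqref{e:F2} applies on all of $[1,\tau_1]$, and there $E$ is nondecreasing up to $o(1)$.

While the particle falls, $\dot r^2+|J|^2/r^2$ does not decrease and $e_{M_0}$ does not increase. So for small $\beta$ it continues to fall until $r=y_1/2$, with $c\le|\dot r|\le C$, where $c$ and $C$ are absolute. In particular it arrives there by an absolute time $\tau_*$, and it spends a time at least $c$ in $y_1/2\le r\le y_1$.

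By \eqref{e:F1} and \eqref{e:F3}, during most of this time a mass at least $M_0/4$ lies between the radii $r$ and $\tau^{2/3}$. By \eqref{e:F2}, $E$ increases by at least $c_1-o(1)$, where $c_1>0$ does not depend on $\beta$. We take $\beta<c_1/4$. For large $k$ we then have $E\ge c_1/4$ from the arrival time until $\tau_1$.

Since $-\Phi_k\ge M_k/r$, on this interval
\[
\frac d{d\tau}(X\cdot\dot X)=|\dot X|^2-\frac{M_k}r\ge2E\ge\frac{c_1}2 .
\]
We take $\tau_1$ large compared with $\tau_*$ and $1/c_1$. At time $\tau_1$ we obtain $X\cdot\dot X>0$ and $r>4/c_1$. Then $\frac12|\dot X|^2\ge E>1/r$, so the particle is free. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:3}}
(1) Let $f$ be a clustering solution, and let \eqref{e:crit} hold for it at $s_1$. For another solution $g$, the difference $g-f$ is transported by the flow of $g$ with the source $\frac23a^{-1}\nabla(\phi_g-\phi_f)\cdot\nabla_pf$. The gradient of the Green function is in $L^1(\Tbb^3)$. Hence, on $[0,s_1]$,
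\[
\frac d{ds}\|g-f\|_1\le C_f\|g-f\|_1 .
\]
Let the data of $g$ converge to those of $f$ in the stated norm. The initial densities then converge in $L^1$ and are bounded in $L^{5/3}$, so $\E_g(0)\to\E_f(0)$. We have $\E_g(s_1)=\E_g(0)-\int_0^{s_1}T_g$, so Fatou's lemma gives $\limsup\E_g(s_1)\le\E_f(s_1)$. Since $\ell$ depends continuously on $\|g\|_\infty$, the criterion \eqref{e:crit} holds for all $g$ near $f$.

(2) By approximation, it is enough to treat a compactly supported background $F_0$. We show that the data $f_n$ constructed above belong to $\mathcal C$ for large $n$ in the chosen subsequence.

By Proposition~\ref{p:eject} and continuity, there is a compact set $\mathcal O$ of labels, with positive Lebesgue measure, whose limit orbits are all free at some time $\tau_2$. By Egorov's theorem, there is a subset of $\mathcal O$ of positive measure on which, for large $n$, the orbits of the $n$-th solution satisfy
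\[
|X|\le C,\qquad X\cdot\dot X>0,\qquad e_1\ge c\qquad\text{at }t=t_c+\tau_2 .
\]
For large $n$ we have $F(q)\ge c\eta n^{-3}$ on $\mathcal O$. So these particles have mass at least $c\eta n^{-3}\ge c\epsilon^{1/4}$.

Their speeds are bounded by Lemma~\ref{l:cheese}(ii). After reducing the constant in $t_4=t_c+c/\epsilon$, they therefore remain in $|x|\le1/3$ until $t_4$. By \eqref{e:escape} they keep $|\dot X|\ge c$. We have $u=\frac32t^{1/3}(\dot X-\dot aX/a)$, and $\dot a\to0$ on this time interval as $n\to\infty$. Hence $T\ge c\epsilon^{1/4}t^{2/3}$ on $[t_c+\tau_2,t_4]$. Since $t_c$ is comparable to $\epsilon^{-3/2}$, we obtain for $s_4=\log a(t_4)$
\[
\E(s_4)\le\E(0)-\frac23\int_{t_c+\tau_2}^{t_4}T\,\frac{dt}t\le C-c\,\epsilon^{1/4}\,t_c^{-1/3}\epsilon^{-1}\le C-c\,\epsilon^{-1/4}.
\]
On the other hand, $\|f_n\|_\infty$ is bounded, so $\ell(s_4)\le C\log(1/\epsilon)$. Thus \eqref{e:crit} holds at $s_4$ for large $n$. By Theorem~\ref{t:1}, $f_n\in\mathcal C$. \qed

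\appendix
\section{Tools of analyses}

\subsection{Cauchy problems of the Vlasov--Poisson system}\label{s:cauchy}
By \cite[Theorem 6.1]{RR}, every datum in $\mathcal X$ has a unique global $C^1$ solution of \eqref{e:VP}, whose support in $p$ is bounded on bounded time intervals. Locally in time, in either direction, it is the limit of the usual iteration in which $f^{j+1}$ is transported by the field of $f^j$. We use two standard consequences.

\emph{Continuous dependence.} Suppose that smooth data at time $t_1$, with unit mass and support in $|p|\le p_1$, converge in $C^\infty$ to a homogeneous state $F$. Then the solutions eventually exist on $[1,t_1]$, have support in $|p|\le p_1+o(1)$, and converge to $F$ in $C^\infty$.

\emph{Propagation of symmetry.} Let $F$ be radial. Suppose that at time $t'$ the function $f-F$ is spherically symmetric and supported in $|X|\le r<a/2$. Suppose also that the physical speeds in $|x|<1/2$ are less than $v$. Then for $t$ slightly larger than $t'$, $f-F$ is spherically symmetric and supported in $|X|\le r+v(t-t')$. Indeed, if this holds for $f^j$, then $\rho^j-1$ is radial and has mean zero. By Newton's theorem, its field is radial and vanishes outside the same ball. So the property passes to $f^{j+1}$.

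\subsection{Existence of dissipative solutions}\label{s:exist}
Take smooth data with positive density, at any initial time. Let $\mathcal P_n$ be the space of trigonometric vector polynomials of degree at most $n$. We look for $u_n(s)\in\mathcal P_n$ and $\rho_n>0$ such that the continuity equation holds exactly, and the momentum equation in \eqref{e:EP} holds when tested against $\mathcal P_n$. A local solution is obtained by contraction. Testing with $u_n$ gives equality in \eqref{e:LI}. By \eqref{e:apriori}, $\int\rho_n|u_n|^2$ and $\|\rho_n\|_\gamma$ are bounded on bounded time intervals, uniformly in $n$.

A nonzero element of $\mathcal P_n$ vanishes only on a null set. By weak compactness, it follows that $\int\rho|u|^2\ge c_n\|u\|_{C^1}^2$ for all $u\in\mathcal P_n$ and all probability densities $\rho$ in a bounded subset of $L^\gamma$. So the approximate solutions are global.

Along a subsequence, $\rho_n\to\rho$ weakly in $L^\gamma$, locally uniformly in time. Hence $\nabla\phi_n\to\nabla\phi$ in $C_{\rm loc}(L^2)$. Also $\rho_nu_n$, $\rho_nu_n\otimes u_n$ and $\kappa\rho_n^\gamma$ converge weakly-$*$ to limits $m$, $\Kbb$ and $P$. Convexity gives $\Kbb\ge m\otimes m/\rho$ and $P\ge\kappa\rho^\gamma$. The relations \eqref{e:mom} and \eqref{e:LI} pass to the limit together with their initial values. This gives a global solution in the class \ref{A1}. In particular, any classical solution can be continued in this class.

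\end{document}
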